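\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand\real{\mathbb R}
\newcommand\rat{\mathbb Q}
\newcommand\ints{\mathbb Z}
\newcommand\comp{\mathbb C}
\newcommand\field{\mathbb F}
\newcommand\proj{\mathbb P}
\newcommand\adele{{\mathbb A}_f}
\newcommand\ord{\mathcal O}
\newcommand\dom{\mathcal D}
\newcommand\Prime{\mathcal P}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Nrd{\operatorname{Nrd}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\End{\operatorname{End}}

\title{\bf Arithmetic Fake Quadrics of Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct two non-homeomorphic smooth projective fourfolds with ample canonical bundle that have the Betti numbers of the four-dimensional quadric $\Gr(2,4)$. Both are arithmetic quotients of the symmetric space of $SU(2,2)$, and we show that one of them is defined over $\rat$. Together with the work of Prasad and Yeung, this proves that an irreducible compact Hermitian symmetric space has an arithmetic fake if and only if it is $\proj^2$, $\proj^4$, $\Gr(2,4)$, or $\Gr(2,5)$.
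\end{abstract}

\section{Introduction}

The Betti numbers of a smooth compact quotient of a bounded symmetric domain are at least those of the compact dual of the domain. When they are equal, the quotient is called a \emph{fake} of the compact dual. Much work has gone into finding such varieties: fake projective planes (\cite{Mu}, \cite{PY1}, \cite{CS}), fake products of projective lines (\cite{Sh}, \cite{Dz}, \cite{LSV}), and fakes of $\proj^4$ and of the Grassmannian $\Gr(2,5)$ (\cite{PY2}). Prasad and Yeung proved that irreducible arithmetic fakes can occur only in type $A_n$ with $n\le4$ (\cite{PY2}, \cite{PY3}). They later reduced type $A_3$ to a few cases (\cite{PY4}), but to our knowledge the existence of a fake of this type has remained open. Among irreducible compact Hermitian symmetric spaces, this leaves exactly one undecided: $\Gr(2,4)$, which is the smooth quadric in $\proj^5$. In this paper we show that it has a fake.

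Our approach comes from Macasieb's classification of derived arithmetic Fuchsian groups of genus two (\cite{Ma}). There, the covolume formula for the unit group of a maximal order determines the index that the required subgroup must have. Local obstructions to the embedding of roots of unity then decide whether a torsion-free subgroup of that index exists. We apply this to a division algebra of degree four over $\rat(\sqrt{-7})$, where the required index is 20. Two new issues arise. First, the algebra contains roots of unity of orders 3 and 4, so its ramification does not exclude them. We exclude them by the discriminant of the involution at the prime 7. Second, the Euler characteristic no longer determines the Betti numbers. We deal with this by showing that the odd cohomology vanishes.

Our main result is Theorem \ref{main}, which gives two fakes of $\Gr(2,4)$ with non-isomorphic fundamental groups. The classification stated in the abstract is Corollary \ref{class}. We do not enumerate all fakes of $\Gr(2,4)$, and we do not treat products such as $\proj^3\times\proj^3$.

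Section \ref{betti} proves the vanishing of the odd cohomology. The method, which combines a theorem of Kottwitz \cite{Ko} with purity, is due to Clozel \cite{Cl}, whose results play the same role in \cite{PY2}. Section \ref{max} constructs the algebra and the order and computes the covolume. The algebra is the degree four analogue of those used in degrees three and five in \cite{Ka}, \cite{PY1}, and \cite{PY2}, and the idea of removing torsion by reduction at a prime above 2 is taken from the work of Prasad and Yeung. Section \ref{tors} determines the torsion and proves the main theorem. In the last section we show that one of our examples is defined over $\rat$. No machine computation is used.

\section{Preliminaries}

We first fix notation and state the results that we will quote.

\subsection{Quotients of the Symmetric Space of $SU(2,2)$}\label{quot}

Let $\dom\subset\Gr(2,4)$ be the set of planes in $\comp^4$ that are positive definite for a Hermitian form of signature $(2,2)$. This is a bounded symmetric domain of dimension four, and $PU(2,2)=U(2,2)/U(1)$ acts on it faithfully and holomorphically. Its compact dual $\Gr(2,4)$ has Betti numbers
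$$1,\ 0,\ 1,\ 0,\ 2,\ 0,\ 1,\ 0,\ 1$$
and Euler characteristic 6. Let $\Pi$ be a torsion-free cocompact lattice in $PU(2,2)$, and let $X=\Pi\backslash\dom$. The following facts are standard (see \cite{BW}, \cite{H}):
\begin{enumerate}
\item[(i)] $X$ is a smooth projective variety with ample canonical bundle.
\item[(ii)] The invariant forms on $\dom$ give an injection $H^*(\Gr(2,4),\comp)\to H^*(X,\comp)$ that respects Hodge types.
\item[(iii)] The Chern numbers of $X$ are those of $\Gr(2,4)$ multiplied by $\chi(X)/6$.
\end{enumerate}
If $\Delta$ is a cocompact lattice in $SU(2,2)$ or $PU(2,2)$, we write
$$\chi(\Delta)=\chi(\Delta'\backslash\dom)/|\Delta:\Delta'|,$$
where $\Delta'$ is any torsion-free subgroup of finite index.

\subsection{Arithmetic Unitary Groups}

Let $k$ be an imaginary quadratic field with ring of integers $R_k$ and discriminant $-d_k$. Let $A$ be a central division algebra of degree four over $k$, with reduced norm $\Nrd$. Suppose that $\dagger$ is an involution of $A$ inducing complex conjugation on $k$, and that on $A\otimes_\rat\real\cong M_4(\comp)$ it is adjoint to a Hermitian form of signature $(2,2)$. We define three algebraic groups over $\rat$ by
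$$
\mathbf{GU}=\{x \mid xx^\dagger\in\mathbf G_m\},\qquad
\mathbf U=\{x\mid xx^\dagger=1\},\qquad
\mathbf G=\{x\in\mathbf U\mid \Nrd x=1\}.
$$
We write $\mathbf U_1$ for the torus of elements of norm one in $k$, and $\mathbf U_1(\ints_p)$ for the group of such elements in $R_k\otimes\ints_p$. A subscript $p$ will denote completion at the rational prime $p$.

The group $\mathbf G$ is simply connected and $\mathbf G(\real)=SU(2,2)$. Since $A$ is a division algebra, $\mathbf G$ is anisotropic over $\rat$, so its arithmetic subgroups are cocompact. We will use the following two theorems (\cite{PR}, Theorems 6.6 and 7.12):
\begin{enumerate}
\item[(i)] (Hasse principle) A $\mathbf G$-torsor over $\rat$ with a real point has a rational point.
\item[(ii)] (Strong approximation) $\mathbf G(\rat)$ is dense in $\mathbf G(\adele)$.
\end{enumerate}

For the group $\mathbf G$, Prasad's covolume formula takes the following form.

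\begin{theorem}[\cite{P}, Theorem 3.7; \cite{BP}, \S4]\label{prasad}
Let $P_p\subset\mathbf G(\rat_p)$ be parahoric subgroups whose product is open in $\mathbf G(\adele)$, and let $\Lambda=\mathbf G(\rat)\cap\prod_pP_p$. Let $M_p$ be the maximal reductive quotient of the special fiber of $P_p$. Put $n_p=10$ if $p$ ramifies in $k$, and $n_p=15$ otherwise. Then
$$
\chi(\Lambda)=6\,d_k^{5/2}\prod_{j=1}^3\frac{j!}{(2\pi)^{j+1}}\prod_p e_p,
\qquad\text{where}\quad e_p=\frac{p^{(\dim M_p+n_p)/2}}{|M_p(\field_p)|}.
$$
\end{theorem}

\subsection{Shimura Varieties}\label{shim}

The group $\mathbf{GU}$ carries the usual Shimura datum of signature $(2,2)$. Identify $\mathbf{GU}_\comp$ with $GL_4\times GL_1$, the second coordinate being the multiplier $xx^\dagger$. The Hodge cocharacter is then $z\mapsto(\mathrm{diag}(z,z,1,1),z)$. Its conjugacy class is fixed by the Galois action $(g,m)\mapsto(m\,{}^tg^{-1},m)$, so the reflex field is $\rat$.

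For a compact open subgroup $K\subset\mathbf{GU}(\adele)$, let $S_K$ be the canonical model of the Shimura variety over $\rat$. It is projective of dimension four, and it is smooth when $K$ is small. One connected component of $S_K(\comp)$ is
$$(\mathbf{GU}(\rat)_+\cap K)\backslash\dom,$$
where the subscript $+$ means that the multiplier is positive. The homomorphism
$$\nu:\mathbf{GU}\to\mathbf G_m\times\mathbf U_1,\qquad \nu(x)=\left(xx^\dagger,\ \Nrd(x)/(xx^\dagger)^2\right)$$
has kernel $\mathbf G$. By \cite{D1}, \S2, the set of connected components of $S_K(\comp)$ is
\begin{equation}\label{components}
\left(\rat_{>0}\times\mathbf U_1(\rat)\right)\backslash\left(\adele^*\times\mathbf U_1(\adele)\right)/\nu(K).
\end{equation}

Fix a prime $l$ and an isomorphism $\overline\rat_l\cong\comp$. There is a decomposition
$$
\varinjlim_K H^i(S_K\times\overline\rat,\overline\rat_l)=\bigoplus_{\pi_f}\pi_f\otimes W^i(\pi_f).
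$$
Here $\pi_f$ runs over the finite parts of the irreducible representations occurring in $L^2(\mathbf{GU}(\rat)\real_{>0}\backslash\mathbf{GU}(\mathbb A))$, and each $W^i(\pi_f)$ is a finite-dimensional Galois representation. In particular, every local component $\pi_p$ is unitary.

For all but finitely many primes $p$ that split in $k$, the component $\pi_p$ is an unramified representation of $\mathbf{GU}(\rat_p)\cong GL_4(\rat_p)\times\rat_p^*$. We write its Satake parameter as $(\alpha_1,\ldots,\alpha_4;\gamma)$. At these primes, Kottwitz's theorem on unitary groups of division algebras reads as follows.

\begin{theorem}[\cite{Ko}, Theorem 1]\label{kott}
For each $\pi_f$ there is a number $a(\pi_f)$ such that, for all but finitely many primes $p$ split in $k$ and all $j\ge1$,
$$
\sum_i(-1)^i\operatorname{tr}\left(\mathrm{Fr}_p^{\,j}\mid W^i(\pi_f)\right)=a(\pi_f)\sum_{r<s}\left(p^2\gamma\,\alpha_r\alpha_s\right)^j.
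$$
\end{theorem}

Here $\mathrm{Fr}_p$ is the geometric Frobenius. Some conventions replace $\pi_p$ by its contragredient, which makes no difference below.

\section{Bounds on the Betti Numbers}\label{betti}

We now show that a congruence quotient of $\dom$ arising from $(A,\dagger)$ is a fake as soon as it has the right Euler characteristic.

\begin{lemma}\label{odd}
If $i$ is odd, then $W^i(\pi_f)=0$ for every $\pi_f$.
\end{lemma}

\begin{proof}
Fix $\pi_f$ and a small $K$ with $\pi_f^K\ne0$. Choose a split prime $p\neq l$ at which Theorem \ref{kott} holds and $S_K$ has good reduction. For $\beta\in\comp^*$, let $m_i(\beta)$ be the multiplicity of $\beta$ as an eigenvalue of $\mathrm{Fr}_p$ on $W^i(\pi_f)$. Let $m(\beta)$ be the number of pairs $r<s$ with $p^2\gamma\alpha_r\alpha_s=\beta$. The sequences $(\beta^j)_{j\ge1}$ are linearly independent, so
\begin{equation}\label{mult}
\sum_i(-1)^im_i(\beta)=a(\pi_f)\,m(\beta).
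\end{equation}
By Deligne's theorem \cite{D2}, $m_i(\beta)=0$ unless $|\beta|=p^{i/2}$. Thus the left side of (\ref{mult}) has at most one nonzero term.

Since $\pi_p$ is unitary, $|\gamma|=1$ and the multisets $\{\bar\alpha_r\}$ and $\{\alpha_r^{-1}\}$ coincide. If we order the $\alpha_r$ by absolute value, it follows that $|\alpha_1\alpha_4|=1$. Take $\beta=p^2\gamma\alpha_1\alpha_4$. Then $m(\beta)>0$ and the left side of (\ref{mult}) is $m_4(\beta)\ge0$. Hence $a(\pi_f)\ge0$.

If $\beta$ were an eigenvalue on $W^i(\pi_f)$ with $i$ odd, the left side of (\ref{mult}) would be negative and the right side would not. So there is no such eigenvalue.
\end{proof}

\begin{proposition}\label{criterion}
Let $\Pi$ be a torsion-free lattice in $PU(2,2)$ that contains the image of $\mathbf{GU}(\rat)_+\cap K$ for some compact open subgroup $K$. If $\chi(\Pi)=6$, then $X=\Pi\backslash\dom$ has the same Betti, Hodge, and Chern numbers as $\Gr(2,4)$.
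\end{proposition}

\begin{proof}
We may take $K$ small. A component of $S_K(\comp)$ is then a finite cover of $X$, so the odd Betti numbers of $X$ vanish by Lemma \ref{odd}. Therefore $\dim H^*(X,\comp)=\chi(X)=6$, and the injection in Section \ref{quot}(ii) is an isomorphism. The statement on Chern numbers is Section \ref{quot}(iii).
\end{proof}

\section{Maximal Orders and Covolumes}\label{max}

\begin{notation}
From now on,
$$k=\rat(\sqrt{-7}),\qquad \lambda=\frac{1+\sqrt{-7}}2,\qquad\theta=\lambda/\bar\lambda,\qquad\zeta=e^{2\pi i/5},\qquad b=\zeta+\zeta^{-1}.$$
We put $E=k(\zeta)$, and we let $\sigma$ be the generator of $\mathrm{Gal}(E|k)$ with $\sigma(\zeta)=\zeta^2$.
\end{notation}

The field $k$ has class number one and its units are $\pm1$. The prime $2=\lambda\bar\lambda$ splits in $k$, the prime 5 is inert, and 7 is the only ramified prime. The ring of integers of $E$ is $R_E=R_k[\zeta]$, and $b$ is a unit of it.

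\subsection{The Algebra}

Let $A$ be the cyclic algebra
$$
A=E\oplus Eu\oplus Eu^2\oplus Eu^3,\qquad u^4=\theta,\qquad uy=\sigma(y)u\quad(y\in E).
$$
At the prime $\lambda$ we have $k_\lambda=\rat_2$, the extension $E_\lambda|k_\lambda$ is unramified of degree four with Frobenius $\sigma$, and $\theta$ is a uniformizer. So $A_\lambda$ is a division algebra with uniformizer $u$ and residue field $\field_{16}$. Similarly $A_{\bar\lambda}$ is a division algebra. In particular, $A$ is a division algebra.

Complex conjugation commutes with $\sigma$, and $\bar\theta=\theta^{-1}$. Hence the rules $y^*=\bar y$ for $y\in E$ and $u^*=u^{-1}$ define an involution $*$ of $A$. We set
$$x^\dagger=b^{-1}x^*b.$$
This is again an involution, and it restricts to complex conjugation on $E$.

To find its signature, identify $A\otimes_\rat\real$ with $M_4(\comp)$ by sending $y\in E$ to $\mathrm{diag}(y,\sigma y,\sigma^2y,\sigma^3y)$ and $u$ to a monomial matrix with entries $1,1,1,\theta$. Since $|\theta|=1$, the involution $*$ becomes the conjugate transpose. So $\dagger$ is adjoint to the Hermitian form with matrix $\mathrm{diag}(b,\sigma b,b,\sigma b)$. As $b>0>\sigma b$, the signature is $(2,2)$.

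\subsection{Maximal Orders}

\begin{proposition}\label{order}
There is a maximal order $\ord$ of $A$ that contains $R_E$, is stable under $\dagger$, and has the following properties:
\begin{enumerate}
\item[(i)] For every odd prime $p$, we have $\ord_p\cong M_4(R_{k,p})$.
\item[(ii)] If $p$ does not split in $k$, then $\ord_p=\End(N_p)$, where $N_p$ is a self-dual lattice for a Hermitian form whose adjoint involution is $\dagger$.
\end{enumerate}
\end{proposition}

\begin{proof}
An order can be specified by its completions, provided that almost all of them agree with those of a fixed lattice in $A$. At $p=2$ we take the unique maximal order of $A_\lambda\times A_{\bar\lambda}$. For $p\ne2,5$ we take
$$\ord_p=\bigoplus_{j=0}^3R_{E,p}\,u^j.$$
This is stable under $\dagger$, because $u$ and $b$ are units in it. It is a matrix algebra over $R_{k,p}$, because $E|k$ is unramified above $p$ and $\theta$ is a unit there.

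It remains to define $\ord_5$ and to check (ii). If $p\ne5$ does not split in $k$, write $\ord_p=\End(N_p)$ and choose a Hermitian form $h$ with adjoint involution $\dagger$. Since $\ord_p$ is stable under $\dagger$, it also preserves the dual lattice of $N_p$. The dual is therefore a scalar multiple of $N_p$.

\smallskip\noindent
\underline{Case 1}: $p\ne5$ is inert. Multiplying $h$ by a power of $p$ makes $N_p$ self-dual.

\smallskip\noindent
\underline{Case 2}: $p=7$. After multiplying $h$ by a power of 7, either $h$ or $h/\sqrt{-7}$ is unimodular on $N_7$. The reduction of that form modulo $\sqrt{-7}$ is symmetric in the first case and alternating in the second. Now $F=R_E/\sqrt{-7}R_E=\field_7(\zeta)$ is a field of degree four over $\field_7$, and $\theta\equiv1\bmod\sqrt{-7}$. Letting $u$ act as $\sigma$, we get
$$\ord_7/\sqrt{-7}\,\ord_7\cong\End_{\field_7}(F).$$
On this algebra $*$ is adjoint to the form $\Tr(x\bar y)$, so $\dagger$ is adjoint to $\Tr(bx\bar y)$. This form is symmetric, and an involution determines its form up to a scalar. So we are in the first case, and $N_7$ is self-dual.

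\smallskip\noindent
\underline{Case 3}: $p=5$. We have $\bar\lambda\equiv\lambda^5\bmod5$, so $\theta\equiv\lambda^{-4}\bmod5$. By Hensel's lemma there is a unit $c\in k_5$ with $c^4=\theta$ and $c\equiv\lambda^{-1}\bmod5$. Letting $u$ act as $c\sigma$ identifies $A_5$ with $\End_{k_5}(E_5)$. The involution $*$ induces complex conjugation on $E_5$, so it is adjoint to a form $\Tr_{E_5|k_5}(\beta x\bar y)$ with $\beta=\bar\beta\ne0$. The relation $u^*=u^{-1}$ says that
$$\sigma(\beta)/\beta=c\bar c.$$
The extension $E_5|k_5$ is totally ramified, with uniformizer $\varpi=1-\zeta$ and different $(\varpi^3)$. Let $n$ be the valuation of $\beta$. Since $\sigma(\varpi)/\varpi=1+\zeta\equiv2\bmod\varpi$, the left side above is congruent to $2^n$. The right side is congruent to $(\lambda\bar\lambda)^{-1}=2^{-1}$. Hence $n$ is odd.

The involution $\dagger$ is adjoint to $\Tr(b\beta x\bar y)$. For this form the dual of $\varpi^jR_{E,5}$ is $\varpi^{-j-n-3}R_{E,5}$. So $N_5=\varpi^{-(n+3)/2}R_{E,5}$ is self-dual, and we take $\ord_5=\End(N_5)$. This order contains $R_{E,5}$.
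\end{proof}

The next lemma will be used both for the covolume and for the torsion.

\begin{lemma}\label{skew}
The quadratic space $N_7/\sqrt{-7}N_7$ over $\field_7$ has nonsquare determinant. If $y\in\ord$ satisfies $y^\dagger=-y$ and $\Nrd y$ is prime to 7, then $\Nrd y$ is a nonsquare modulo $\sqrt{-7}$.
\end{lemma}

\begin{proof}
Let $J$ be a Gram matrix of this space, and let $Y$ be the matrix by which $y$ acts on it. Then $JY$ is invertible and skew-symmetric, so its determinant is a square. Thus $\det J$ and $\det Y\equiv\Nrd y$ lie in the same square class. For the particular element $y=\zeta-\zeta^{-1}$ we have $\Nrd y=N_{E|k}(y)=5$, which is not a square modulo 7. Both statements follow.
\end{proof}

\subsection{Covolumes}

Let $\Lambda=\{x\in\ord\mid xx^\dagger=1,\ \Nrd x=1\}$. Note that $-1$ and $\zeta$ belong to $\Lambda$.

\begin{proposition}\label{vol}
$\chi(\Lambda)=6/5$.
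\end{proposition}

\begin{proof}
Put $P_p=\mathbf G(\rat_p)\cap\ord_p$. For $p\ne2,7$, Proposition \ref{order} shows that $P_p$ is hyperspecial. The group $P_2=SL_1(A_\lambda)$ is the unique parahoric subgroup of $\mathbf G(\rat_2)$, and $M_2$ is the norm one torus of $\field_{16}|\field_2$. The group $P_7$ is the stabilizer of a self-dual lattice. It is therefore parahoric, and $M_7$ is the special orthogonal group of $N_7/\sqrt{-7}N_7$ (cf. \cite{T}, \S3). By Lemma \ref{skew}, this is the nonsplit form $SO_4^-$.

Let $\psi$ be the quadratic character of $k$, and set
$$e_p'=e_p\,(1-p^{-2})(1-\psi(p)p^{-3})(1-p^{-4}).$$
The local data are as follows:
$$
\begin{array}{c||c|c|c|c}
p & M_p & \dim M_p & |M_p(\field_p)| & e'_p\\\hline\hline
p\ne2,7 & SL_4\text{ or }SU_4 & 15 & p^6(p^2-1)(p^3-\psi(p))(p^4-1) & 1\\
2 & \text{torus} & 3 & 15 & 21\\
7 & SO_4^- & 6 & 7^2(7^4-1) & 48
\end{array}
$$
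Indeed,
$$
e'_2=\frac{2^9}{15}\cdot\frac34\cdot\frac78\cdot\frac{15}{16}=21,\qquad
e'_7=\frac{7^8}{7^2(7^4-1)}\cdot\frac{(7^2-1)(7^4-1)}{7^6}=48.
$$

The generalized Bernoulli number $B_{3,\psi}$ is
$$\sum_{n=1}^6\psi(n)\left(\frac{n^3}7-\frac{3n^2}2+\frac{7n}2\right)=-\frac{295}7+\frac{147}2-\frac{49}2=\frac{48}7.$$
So $L(-2,\psi)=-16/7$, and the functional equation gives $L(3,\psi)=32\pi^3/(343\sqrt7)$. Therefore
$$
\frac{\zeta_\rat(2)}{(2\pi)^2}=\frac1{24},\qquad
\frac{7^{5/2}\cdot2\,L(3,\psi)}{(2\pi)^3}=\frac87,\qquad
\frac{6\,\zeta_\rat(4)}{(2\pi)^4}=\frac1{240}.
$$
Substituting into Theorem \ref{prasad}, we obtain
$$
\chi(\Lambda)=6\cdot\frac1{24}\cdot\frac87\cdot\frac1{240}\cdot21\cdot48=\frac65 .
$$
\end{proof}

We now enlarge $\Lambda$. Let
$$\Gamma=\{x\in\ord[\tfrac12]\mid xx^\dagger=1\},\qquad Z=\Gamma\cap k,\qquad P\Gamma=\Gamma/Z\subset PU(2,2).$$
The group $Z$ consists of the elements of $k$ of norm one that are units away from 2, so $Z=\{\pm\theta^j\mid j\in\ints\}$.

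\begin{lemma}\label{norms}
For every odd prime $p$, the reduced norm maps $\mathbf U(\rat_p)\cap\ord_p$ onto $\mathbf U_1(\ints_p)$. Moreover, $\Nrd(\Gamma)=Z$.
\end{lemma}

\begin{proof}
If $p$ splits in $k$, the local map is $\det:GL_4(\ints_p)\to\ints_p^*$. Otherwise $N_p$ has an orthogonal basis, and we can multiply one basis vector by any element of $\mathbf U_1(\ints_p)$.

Clearly $\Nrd(\Gamma)\subset Z$. For $t\in Z$, the fiber of $\Nrd:\mathbf U\to\mathbf U_1$ over $t$ is a $\mathbf G$-torsor with a real point, so it has a rational point. By the first statement it has a point in $\ord_p$ for every odd $p$. By strong approximation it has a rational point lying in all of these $\ord_p$, and such a point is in $\Gamma$.
\end{proof}

Since $\Nrd(Z)=\langle\theta^4\rangle$, the reduced norm induces a surjection
$$\delta:P\Gamma\to Z/\langle\theta^4\rangle\cong\ints/2\ints\times\ints/4\ints.$$
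An element of reduced norm 1 is automatically integral at $\lambda$ and $\bar\lambda$, so the kernel of $\delta$ is $P\Lambda=\Lambda/\{\pm1\}$. Hence $P\Gamma$ is a cocompact arithmetic lattice in $PU(2,2)$, and
\begin{equation}\label{chi}
\chi(P\Gamma)=\frac{\chi(P\Lambda)}8=\frac{2\chi(\Lambda)}8=\frac6{20}.
\end{equation}

\section{Torsion-free Subgroups}\label{tors}

By (\ref{chi}) and Proposition \ref{criterion}, it suffices to find torsion-free congruence subgroups of index 20 in $P\Gamma$. We begin with the roots of unity.

\begin{lemma}\label{roots}
The group $\Lambda$ contains no element of order 3 or 4.
\end{lemma}

\begin{proof}
Suppose that $x$ is such an element, and put $y=x-x^{-1}\in\ord$. Then $y^\dagger=-y$. Since $A$ is a division algebra, $x^2+x+1=0$ or $x^2+1=0$, so $y^2=-3$ or $y^2=-4$. In either case $k(y)$ is a quadratic extension of $k$, and
$$\Nrd y=N_{k(y)|k}(y)^2\in\{9,16\}.$$
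These are nonzero squares modulo 7, which contradicts Lemma \ref{skew}.
\end{proof}

\begin{remark}
The fields $k(\sqrt{-3})$ and $k(\sqrt{-1})$ both embed in $A$, because $\lambda$ and $\bar\lambda$ do not split in them. So the splitting criterion used for quaternion algebras in \cite{Ma} gives no obstruction here, and Lemma \ref{skew} takes its place.
\end{remark}

\begin{lemma}\label{prime}
Let $g\in P\Gamma$ have prime order $q$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $q=5$, and $g$ is represented by an element of order 5 in $\Lambda$;
\item[(ii)] $q=2$, and $\delta(g)=\theta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $q$ is odd. Then $\delta(g)=1$, so $g$ is represented by some $x\in\Lambda$, and after a change of sign $x$ has order $q$. The degree of the subfield $k(x)$ of $A$ over $k$ divides 4. This degree is 3 if $q=7$ and is $q-1$ otherwise. So $q$ is 3 or 5, and Lemma \ref{roots} excludes 3.

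Suppose that $q=2$, and let $x\in\Gamma$ represent $g$. Then $x\notin k$ and $x^2=z\in Z$. It follows that $k(x)$ is quadratic over $k$ and that $\Nrd x=z^2$. Multiplying $x$ by a power of $\theta$, we may assume that $z\in\{\pm1,\pm\theta\}$. If $z=1$, then $x=\pm1$, which is not the case. If $z=-1$, then $x$ is an element of order 4 in $\Lambda$, contrary to Lemma \ref{roots}. Hence $z=\pm\theta$ and $\Nrd x=\theta^2$.
\end{proof}

Both kinds of torsion can be detected at the prime $\lambda$. Let $\Prime$ be the maximal ideal of the maximal order $\ord_\lambda$ of $A_\lambda$. Since $k_\lambda^*=\langle u^4\rangle\times(1+2\ints_2)$, we have
$$A_\lambda^*/k_\lambda^*(1+\Prime)\cong\field_{16}^*\rtimes\ints/4\ints,$$
where the generator $u$ of $\ints/4\ints$ acts by squaring. The quotient of this group by $\field_4^*$ is the Frobenius group $F_{20}=\ints/5\ints\rtimes\ints/4\ints$. We obtain a homomorphism
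$$\rho:P\Gamma\to F_{20}.$$
The image of $\rho(g)$ in $\ints/4\ints$ is the valuation of $\delta(g)$ at $\lambda$, taken modulo 4.

Since $1+\Prime$ is a pro-2 group, every element of order 5 in $\Lambda$ has nontrivial image in $\field_{16}^*/\field_4^*$. This applies in particular to $\zeta$. Together with the surjectivity of $\delta$, it shows that $\rho$ is surjective.

Fix a subgroup $C$ of order 4 in $F_{20}$, and define
$$
\Pi_1=\ker\rho,\qquad \Pi_2=\rho^{-1}(C)\cap\delta^{-1}\left(\{1,-\theta^2\}\right).
$$

\begin{theorem}\label{main}
The groups $\Pi_1$ and $\Pi_2$ are non-isomorphic torsion-free cocompact arithmetic lattices in $PU(2,2)$. The quotients $X_1=\Pi_1\backslash\dom$ and $X_2=\Pi_2\backslash\dom$ are smooth projective fourfolds with ample canonical bundle, and they have the same Betti, Hodge, and Chern numbers as the quadric $\Gr(2,4)$.
\end{theorem}

\begin{proof}
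The index of $\Pi_1$ in $P\Gamma$ is 20. The subgroup $\rho^{-1}(C)$ has index 5. Since $P\Gamma=\langle\zeta\rangle\,\rho^{-1}(C)$ and $\delta(\zeta)=1$, the map $\delta$ is still surjective on $\rho^{-1}(C)$. As $\{1,-\theta^2\}$ is a subgroup of index 4 in $Z/\langle\theta^4\rangle$, the index of $\Pi_2$ is also 20. By (\ref{chi}),
$$\chi(\Pi_1)=\chi(\Pi_2)=6.$$

Let $g\in P\Gamma$ have prime order. In case (i) of Lemma \ref{prime}, $\rho(g)$ has order 5, so $g$ lies in neither group. In case (ii), $\rho(g)$ has image 2 in $\ints/4\ints$, so $g\notin\Pi_1$. Also $\theta^2\notin\{1,-\theta^2\}$ in $Z/\langle\theta^4\rangle$, so $g\notin\Pi_2$. Hence both groups are torsion-free.

Let $K$ consist of the elements of $\mathbf{GU}(\adele)$ that lie in $\prod_p\ord_p^*$ and are congruent to 1 modulo 6. The multiplier of an element of $\mathbf{GU}(\rat)_+\cap K$ is a positive unit of $\ints$, so it equals 1. Its reduced norm is $\pm1$ and is congruent to 1 modulo 3, so it also equals 1. The image of such an element therefore lies in $\ker\delta\cap\ker\rho\subset\Pi_1\cap\Pi_2$. Proposition \ref{criterion} and Section \ref{quot}(i) now give the statements about $X_1$ and $X_2$.

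Finally, suppose that $\Pi_1\cong\Pi_2$. By Mostow rigidity \cite{Mo}, the isomorphism extends to an automorphism over $\real$ of the adjoint group of $\mathbf G$. This automorphism carries a Zariski dense set of rational points to rational points, so it is defined over $\rat$. Over $\rat_2$ the adjoint group is $PGL_1(A_\lambda)$. Each of its automorphisms is induced either by an automorphism of $A_\lambda$ or by an anti-automorphism followed by inversion. So each preserves the subgroup of elements whose reduced norm has valuation divisible by 4. This subgroup contains $\Pi_1$. It does not contain $\Pi_2$, since $-\theta^2\in\delta(\Pi_2)$. This is a contradiction.
\end{proof}

\begin{corollary}\label{class}
An irreducible compact Hermitian symmetric space has an arithmetic fake if and only if it is one of
$$\proj^2,\qquad\proj^4,\qquad\Gr(2,4),\qquad\Gr(2,5).$$
\end{corollary}

\begin{proof}
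By \cite{PY2} and \cite{PY3}, a space with an arithmetic fake is of type $A_n$ with $n\le4$. It is therefore $\proj^1$, $\proj^3$, or one of the four spaces listed. The first two are impossible, because a compact ball quotient of odd dimension has negative Euler characteristic. Arithmetic fakes of $\proj^2$ are constructed in \cite{PY1}, and of $\proj^4$ and $\Gr(2,5)$ in \cite{PY2}. The remaining case is Theorem \ref{main}.
\end{proof}

\section{An Example Defined over $\rat$}

A fake projective plane has no antiholomorphic automorphism (\cite{KK}), so it cannot be defined over $\real$. The fourfold $X_1$ behaves differently.

\begin{proposition}
The variety $X_1$ has a model over $\rat$. The group $F_{20}$ acts faithfully on $X_1$ by holomorphic automorphisms.
\end{proposition}

\begin{proof}
The second statement holds because $\Pi_1$ is normal in $P\Gamma$ with quotient $F_{20}$.

For the first, let $K$ consist of the elements of $\mathbf{GU}(\adele)\cap\prod_p\ord_p^*$ whose component at $\lambda$ reduces into $\field_4^*$. The group $\mathbf{GU}(\rat)_+\cap K$ consists of the elements of $\Gamma$ with reduced norm $\pm1$ that reduce into $\field_4^*$. Its image in $PU(2,2)$ is $\Pi_1$. So $X_1$ is a component of $S_K(\comp)$, and it suffices to show that $S_K(\comp)$ is connected.

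We claim that $\nu(K)=\prod_p\left(\ints_p^*\times\mathbf U_1(\ints_p)\right)$. First, every $m\in\ints_p^*$ is the multiplier of an element of $K$. For $p\ne7$, we take a scalar in $R_{k,p}^*$ of norm $m$, with component 1 at $\lambda$ when $p=2$. For $p=7$, we take $y\in\ints_7[\zeta]^*$ with $y\bar y=m$, which exists because $\rat_7(\zeta)$ is unramified over $\rat_7(b)$. Second, every element of $\mathbf U_1(\ints_p)$ is the reduced norm of an element of $K$ with multiplier 1. For odd $p$ this is Lemma \ref{norms}. For $p=2$ we have $\mathbf U(\rat_2)=A_\lambda^*$, and the norm from the unramified extension $E_\lambda$ maps $1+2R_{E,\lambda}$ onto $1+2\ints_2=\ints_2^*$. This proves the claim.

Now $\adele^*=\rat_{>0}\prod_p\ints_p^*$. An element of $\mathbf U_1(\adele)$ generates a fractional ideal of the form $I\bar I^{-1}$, and $I=(y)$ is principal. So this element lies in $(y/\bar y)\prod_p\mathbf U_1(\ints_p)$. The set (\ref{components}) is therefore a single point.
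\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} A.~Borel and G.~Prasad. Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups. {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 69:119--171, 1989.

\bibitem{BW} A.~Borel and N.~Wallach. {\em Continuous cohomology, discrete subgroups, and representations of reductive groups}. Amer. Math. Soc., second edition, 2000.

\bibitem{CS} D.~I. Cartwright and T.~Steger. Enumeration of the 50 fake projective planes. {\em C. R. Math. Acad. Sci. Paris}, 348:11--13, 2010.

\bibitem{Cl} L.~Clozel. On the cohomology of Kottwitz's arithmetic varieties. {\em Duke Math. J.}, 72:757--795, 1993.

\bibitem{D1} P.~Deligne. Travaux de Shimura. In {\em S\'eminaire Bourbaki 1970/71}, Exp. 389, Lecture Notes in Math. 244, pages 123--165. Springer, 1971.

\bibitem{D2} P.~Deligne. La conjecture de Weil. I. {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 43:273--307, 1974.

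\bibitem{Dz} A.~D\v{z}ambi\'c. Varieties of general type with the same Betti numbers as $\proj^1\times\proj^1\times\cdots\times\proj^1$. {\em Geom. Topol.}, 19:2257--2276, 2015.

\bibitem{H} F.~Hirzebruch. Automorphe Formen und der Satz von Riemann-Roch. In {\em Symposium internacional de topolog\'{\i}a algebraica}, pages 129--144. Mexico City, 1958.

\bibitem{Ka} F.~Kato. On the Shimura variety having Mumford's fake projective plane as a connected component. {\em Math. Z.}, 259:631--641, 2008.

\bibitem{KK} V.~M. Kharlamov and Vik.~S. Kulikov. On real structures of rigid surfaces. {\em Izv. Math.}, 66:133--150, 2002.

\bibitem{Ko} R.~E. Kottwitz. On the $\lambda$-adic representations associated to some simple Shimura varieties. {\em Invent. Math.}, 108:653--665, 1992.

\bibitem{LSV} B.~Linowitz, M.~Stover, and J.~Voight. Commensurability classes of fake quadrics. {\em Selecta Math. (N.S.)}, 25, 2019.

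\bibitem{Ma} M.~L. Macasieb. Derived arithmetic Fuchsian groups of genus two. arXiv:0803.1519, 2008.

\bibitem{Mo} G.~D. Mostow. {\em Strong rigidity of locally symmetric spaces}. Ann. of Math. Studies 78. Princeton University Press, 1973.

\bibitem{Mu} D.~Mumford. An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$. {\em Amer. J. Math.}, 101:233--244, 1979.

\bibitem{PR} V.~Platonov and A.~Rapinchuk. {\em Algebraic groups and number theory}. Academic Press, 1994.

\bibitem{P} G.~Prasad. Volumes of $S$-arithmetic quotients of semi-simple groups. {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 69:91--117, 1989.

\bibitem{PY1} G.~Prasad and S.-K. Yeung. Fake projective planes. {\em Invent. Math.}, 168:321--370, 2007.

\bibitem{PY2} G.~Prasad and S.-K. Yeung. Arithmetic fake projective spaces and arithmetic fake Grassmannians. {\em Amer. J. Math.}, 131:379--407, 2009.

\bibitem{PY3} G.~Prasad and S.-K. Yeung. Nonexistence of arithmetic fake compact Hermitian symmetric spaces of type other than $A_n$ $(n\le4)$. {\em J. Math. Soc. Japan}, 64:683--731, 2012.

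\bibitem{PY4} G.~Prasad and S.-K. Yeung. Arithmetic fake compact Hermitian symmetric spaces of type $A_3$. Preprint.

\bibitem{Sh} I.~H. Shavel. A class of algebraic surfaces of general type constructed from quaternion algebras. {\em Pacific J. Math.}, 76:221--245, 1978.

\bibitem{T} J.~Tits. Reductive groups over local fields. In {\em Automorphic forms, representations and $L$-functions}, Proc. Sympos. Pure Math. 33, Part 1, pages 29--69. Amer. Math. Soc., 1979.

\end{thebibliography}

\end{document}
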